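\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\F{\mathcal{F}}
\def\D{\mathcal{D}}
\def\En{\mathcal{E}}
\def\d{\mathrm{d}}
\def\eps{\varepsilon}
\def\supp{\mathrm{supp}\,}
\def\dist{\mathrm{dist}}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Pte}{Proposition}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}\newtheorem*{key}{Key words}
\newtheorem*{ams}{A.M.S. Classification}
\theoremstyle{remark}\newtheorem{Rque}{Remark}

\begin{document}
\title{Storage of files at the nearest free site of a planar hardware: \\ the scaling limit at saturation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Unit files arrive at uniform points of a two-dimensional torus carrying $N$ sites, and each one takes the nearest free site. This is a planar form of Knuth's parking problem, and it is also the greedy algorithm for online matching. We prove that the free space near saturation has a scaling limit. The limit is a function of a white noise and is the same for lattice sites and for random sites. In infinite volume it is isotropic and self-similar, and it has zero area. It follows that the mean total displacement is asymptotic to a constant times $N\log N$. The constant for random sites is $\sqrt2$ times the constant for the lattice.
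\end{abstract}
\begin{key}Parking problem. Data storage. Online matching. Scaling limit. Voronoi diagram. Brunn--Minkowski inequality.
\end{key}
\begin{ams}60D05, 60F17, 60K35, 68W27.
\end{ams}

\section{Introduction}

On a one-dimensional hardware, the approach to saturation in Knuth's parking problem is well understood. Chassaing and Louchard \cite{CL} showed that when about $\sqrt N$ of the $N$ sites remain free, the occupied blocks have a Brownian limit, related to the additive coalescent. Bertoin and Miermont \cite{BM} extended this to files of random sizes, and Marckert and Varin \cite{MV} to a wide class of storage rules. Bansaye \cite{B1,B2} treated the whole line, obtaining the asymptotics at saturation and the evolution of the block around a given point. These results rest on exact formulas. In Knuth's model, the free space is the set where a random walk, or a Lévy process, equals its past infimum. No such description is known on a surface, where the free space depends on the order of arrival of the files. The purpose of this paper is to obtain the limit at saturation in that case. \\

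The hardware is the torus $\T_n=\R^2/(n\mathbb Z)^2$, of area $N=n^2$, and it carries $N$ sites. We consider two arrangements of the sites and attach a constant $\sigma$ to each.
\begin{itemize}
\item[(L)] The sites form the lattice $\mathbb Z^2$, translated by a uniform vector of $[0,1[^2$. Here $n$ is an integer and $\sigma=1$.
\item[(R)] The sites are independent and uniform. Here $\sigma=\sqrt2$.
\end{itemize}
Files of unit size arrive according to a Poisson point process with intensity $\d t\otimes\d x$. Each occupies for ever the free site closest to its arrival point. We write $F(t)$ for the set of free sites at time $t$, $F_k$ for this set when it has $k$ elements, and $D_k=\dist(0,F_k)$. Thus $D_k$ is the radius of the largest full disc around a typical point. It is also distributed as the displacement of the next file. The sum of the $N$ displacements is denoted by $\mathcal C_N$. \\

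In case (R), this is the greedy algorithm for online matching of random points, whose average cost was first studied by Tsai, Tang and Chen \cite{TTC}. Balkanski, Faenza and Périvier \cite{BFP} proved that on the line it is within a constant factor of the optimal matching. Yang and Yu \cite{YY} recently proved the same in dimensions $d\geq3$. For $d=2$ they bound the factor by $O(\sqrt{\log N})$, and they also give a lower bound. The planar optimum is of order $N\sqrt{\log N}$ in our units \cite{AKT}, so the order $N\log N$ of $\E\,\mathcal C_N$ is not claimed as new here. For a different rule, in which cars perform random walks on $\mathbb Z^d$, critical orders of growth are studied by Bou-Rabee and Panagiotis \cite{BP}. To our knowledge, neither a limit for the free space nor an asymptotic equivalent of the cost was known for the nearest site rule in any dimension $d\geq 2$. \\

We prove that when about $\sqrt N$ sites remain, the free space rescaled to the unit torus converges as a process. The limit is a measurable function of a white noise, and is the same for (L) and (R) (Theorem \ref{torus}). This is the planar counterpart of the theorem of Chassaing and Louchard. When $\sqrt N\ll k\ll N$, the set $\frac{k}{\sigma N}F_k$ converges to a random closed subset of the plane. This set is isotropic, belongs to a self-similar family, has zero area and has Hausdorff dimension at least one (Theorem \ref{plane}). If $\gamma\in]0,\infty[$ is its mean distance to the origin, then (Corollary \ref{cost})
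$$\E D_k\sim\gamma\sigma\frac Nk,\qquad \E\,\mathcal C_N\sim\frac{\gamma\sigma}2\,N\log N.$$

The proof starts from an exact representation of the storage as a deterministic erosion of random masses (Section 2), which yields a priori estimates (Section 3). The main tool is a stability inequality for the erosion, derived from the Brunn--Minkowski inequality (Theorem \ref{stab}). It bounds the discrepancy between two erosions, summed over \emph{all} scales, by an $H^{-1}$ distance between the initial masses. In the plane, this distance stays bounded for two hardwares driven by the same noise. They must therefore nearly agree on some long range of scales. A second use of the inequality shows that they keep agreeing until saturation (Section 5). A locality estimate then removes the torus (Section 6).

\section{Preliminaries}

The letters $c,C$ denote positive absolute constants. We write $|A|$ for the area of a set and $|\mu|$ for the mass of a measure. Sets and measures on a torus are identified with their periodic lifts. Squares are half-open, with sides parallel to the axes. For a nonempty closed set $F$, let $d_F(x)=\dist(x,F)$ and let $p_F(x)$ be the nearest point of $F$. For almost every $x$ this point is unique and $\nabla d_F^2(x)=2(x-p_F(x))$. Let $V_F$ be the image of Lebesgue measure by $p_F$. If $F$ is finite, $V_F(y)$ is the area of the Voronoi cell of $y$. \\

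The \emph{erosion} of a measure $\mu$ on $\T_n$ with finitely many atoms is defined by
$$\mu_t=\mu-\int_0^tV_{\supp\mu_u}\,\d u,\qquad 0\leq t\leq|\mu|/N,$$
and $\mu_t=0$ afterwards. Each atom loses mass at a rate equal to the area of its current cell, until it is exhausted. We also count time backwards from saturation, and call
$$\mu^{[\eps]}=\mu_{(|\mu|/N-\eps)_+}$$
the state at \emph{lead} $\eps$. Its mass is $\min(|\mu|,\eps N)$.

\begin{Lem}\label{rep}
Give the sites independent exponential masses $m_y$ of mean one, and let $\mu=\sum m_y\delta_y$. Then $(\supp\mu_t)_{t\geq0}$ has the law of $(F(t))_{t\geq0}$. At the first time when $k$ atoms remain, their masses are independent standard exponentials given the past of the support.
\end{Lem}
\begin{proof}
Start from a support $F$. By lack of memory, the first atom is exhausted after an exponential time of rate $N$, it is $y$ with probability $V_F(y)/N$, and the other masses are then independent standard exponentials. These are the transitions of the storage process.
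\end{proof}

In all probabilistic statements, $\mu$ is this random measure, $M=|\mu|$, $F(t)=\supp\mu_t$ and $F^{[\eps]}=\supp\mu^{[\eps]}$. The law of $\mu$ is invariant under translations. The chain $(F_k)$ is independent of the jump times, so
\begin{equation}\label{lead}
F^{[\eps]}=F_\kappa,\quad\text{where $\kappa$ is independent of $(F_k)$ and has the law of }\min(N,1+\mathrm{Poisson}(\eps N)).
\end{equation}

We next describe how the erosion depends on the masses. Fix a finite set $F$ and masses $m\in[0,\infty[^F$. Label the sites $y_1,y_2,\ldots$ so that their exhaustion times satisfy $T_1\geq T_2\geq\cdots$. Put $F_k=\{y_1,\ldots,y_k\}$, $b_1=V_{F_1}$ and $b_k=V_{F_k}-V_{F_{k-1}}$. Integrating the equation from $t$ to saturation gives
\begin{equation}\label{lin}
\mu_t=\sum_k(T_k-t)_+\,b_k.
\end{equation}
Conversely, for any labelling and any ordered nonnegative times, (\ref{lin}) defines an erosion. At $t=0$ it is a triangular system with diagonal entries $b_k(y_k)>0$. Hence $[0,\infty[^F$ is a finite union of closed polyhedral cones, on each of which the labelling is fixed and the exhaustion times are linear in $m$. In particular $\mu_t$ is continuous and piecewise linear in $m$.

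Suppose that the $T_k$ are distinct, and define a random walk on the sites. A walker at $y_k$ waits until time $T_k$. It then picks a uniform point $x$ of the cell $C_k\subset\R^2$ of $y_k$ in $F_k$, and jumps to $p_{F_{k-1}}(x)$. It is killed at time $T_1$. Let $P_t(y,\cdot)$ be its law at time $t$ when started at $y$, and $Z_t\in\R^2$ the sum of its jumps. The jump probabilities are the natural neighbour coordinates of Sibson \cite{S}, who proved that the jumps are centred.

\begin{Lem}\label{walk}
For almost every $m$, we have $\partial\mu_t/\partial m_y=P_t(y,\cdot)$. In particular $\mu_t(A)$ is nondecreasing and $1$-Lipschitz in each mass. Moreover, for $t<T_1$,
$$\sum_{y\in F}V_F(y)\,\E_y|Z_t|^2\leq3\int_{\T_n}d_{\supp\mu_t}^2.$$
\end{Lem}
\begin{proof}
By construction, $b_kP_t=0$ if $T_k\leq t$ and $b_kP_t=b_k$ otherwise. Differentiating (\ref{lin}) at times $0$ and $t$ gives the first claim. We also get $V_FP_t=V_{\supp\mu_t}$.

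Let $k\geq2$, and let $S\supset C_k$ be the closed square of side $n$ centred at $y_k$. The function $f=d^2_{F_{k-1}}-d^2_{F_k}$ is nonnegative, periodic and Lipschitz, and it vanishes on $S\setminus C_k$. On $C_k$, with $j(x)=p_{F_{k-1}}(x)-y_k$,
$$\nabla f=-2j,\qquad f=|j|^2+(x-y_k)\cdot\nabla f.$$
Periodicity gives $\int_{C_k}j=0$, so the walk is a martingale. The divergence theorem gives $\int_S(x-y_k)\cdot\nabla f\geq-2\int_Sf$, whence $\int_{C_k}|j|^2\leq3\int_Sf$. Under the initial measure $V_F$, the weight of $y_k$ just before time $T_k$ is $|C_k|$. Summing over the $k$ such that $T_k\leq t$ ends the proof.
\end{proof}

The last lemma will let us pass from measures to their supports.

\begin{Lem}\label{clear}
If $\mu_t(B(x,3\delta))<a\,|B(x,\delta)|$, then $\mu_{t+a}(B(x,\delta))=0$.
\end{Lem}
\begin{proof}
As long as an atom remains in $B(x,\delta)$, every point of this disc has its nearest atom in $B(x,3\delta)$. The larger disc then loses mass at rate at least $|B(x,\delta)|$.
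\end{proof}

\section{Estimates near saturation}

Let $\vartheta$ be the counting measure of the sites in case (L), and Lebesgue measure in case (R). Given the translation in (L), the intensity of $\mu_t$ and that of $\mu^{[\eps]}$ are proportional to $\vartheta$, by symmetry. Throughout this section, $0<\eps\leq1$ and $Q$ is a square of side $r\in[1,n]$, so that $r^2/4\leq\vartheta(Q)\leq4r^2$.

The first proposition says that full regions have size $O(1/\eps)$, and that a square of side $r\leq1/\eps$ holds a mass $O(r)$. A bound of the same form as (i) was obtained for hash tables in \cite{GPW}.

\begin{Pte}\label{apriori}
(i) We have $\P(F(1-\eps)\cap Q=\varnothing)\leq e^{-\eps^2r^2/16}$. Moreover $\P(D_k>a)\leq Ce^{-c(ka/N)^2}$ for all $a>0$, and
$$\E\min\big(n,d_{F(1-\eps)}(0)\big)^2\leq C\eps^{-2},\qquad\E\,d_{F^{[\eps]}}(0)^2\leq C\eps^{-2}.$$
(ii) We have $\E\exp\big(\mu_{1-\eps}(Q)/2r\big)\leq e^{2\eps r+6}$ and $\E\,\mu^{[\eps]}(Q)^3\leq C(r+\eps r^2)^3$.
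\end{Pte}

The second one says that on scales larger than $1/\eps$, the erosion preserves the initial fluctuation
$$W(Q)=\mu(Q)-M\vartheta(Q)/N.$$

\begin{Pte}\label{fluct}
The variable $Y=\mu^{[\eps]}(Q)-\min(M/N,\eps)\,\vartheta(Q)-W(Q)$ satisfies $\E Y^2\leq Cr/\eps$.
\end{Pte}

\begin{proof}[Proof of Proposition \ref{apriori}]
Let $\lambda<1$, let $m$ be a standard exponential, and let $g$ be nondecreasing and $1$-Lipschitz with $g(0)=0$. Whatever the sign of $\lambda$,
$$\E e^{\lambda g(m)}=1+\lambda\int_0^\infty g'(a)e^{\lambda g(a)-a}\d a\leq1+\lambda\int_0^\infty g'(a)e^{-(1-\lambda)a}\d a=1+\lambda\,\E g\Big(\frac m{1-\lambda}\Big).$$
We may let $g$ depend on an independent position and average over it, and then use $1+x\leq e^x$. By Lemma \ref{walk}, $\mu_t(Q)$ is nondecreasing and $1$-Lipschitz in each mass, and it does not depend on the position of a site of mass zero. These properties survive averaging over other sites. So we can apply the inequality to the sites one after the other, which replaces $\mu$ by $\mu/(1-\lambda)$. Given the translation in (L), we obtain
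\begin{equation}\label{lap}
\log\E e^{\lambda\mu_t(Q)}\leq\lambda\,\vartheta(Q)\,\E\Big(\frac M{(1-\lambda)N}-t\Big)_+.
\end{equation}

(i) Take $t=1-\eps$ and $\lambda=-\eps/2$. By Jensen's inequality the last expectation is at least $\eps/2$, which gives the first bound. If $\eps=k/N$, then with probability at least $1/2$, independently of $F_k$, at least $N-k$ files arrive before time $1-\eps$. So $\P(F_k\cap Q=\varnothing)\leq2e^{-\eps^2r^2/16}$. The remaining claims follow, using (\ref{lead}) and $\E\kappa^{-2}\leq C(\eps N)^{-2}$ for the last one.

(ii) Take $t=1-\eps$ and $\lambda=1/2r$. Since $\E|M/N-1|\leq1/n$, the last expectation in (\ref{lap}) is at most $\eps+3/r$. This gives the first bound. Now let $t=(1-2\eps-1/r)_+$. The first bound gives $\E\mu_t(Q)^3\leq C(r+\eps r^2)^3$. We have $\mu^{[\eps]}\leq\mu_t$ unless $M/N<1-\eps-1/r$. This event has probability at most $CN^{-3}(\eps+1/r)^{-6}$, by the sixth moment of $M$. As $|\mu^{[\eps]}|\leq\eps N$, it contributes at most $Cr^3$.
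\end{proof}

\begin{proof}[Proof of Proposition \ref{fluct}]
Given the translation in (L), $Y$ is centred. It does not depend on the position of a site of mass zero. We combine the Efron--Stein inequality with Hardy's inequality $\E(g(m)-g(0))^2\leq4\,\E g'(m)^2$ for the exponential law, and get
$$\E Y^2\leq4\,\E\sum_y(\partial Y/\partial m_y)^2.$$
If $M\leq\eps N$ then $Y=0$. Otherwise, with $t=M/N-\eps$, Lemma \ref{walk} gives
$$\frac{\partial Y}{\partial m_y}=\big[P_t(y,Q)-\mathbf 1_Q(y)\big]-\frac{V_{F^{[\eps]}}(Q)-\vartheta(Q)}N.$$
Both terms lie in $[-1,1]$, so
$$\sum_y(\partial Y/\partial m_y)^2\leq2\sum_y|P_t(y,Q)-\mathbf 1_Q(y)|+2\,|V_{F^{[\eps]}}(Q)-\vartheta(Q)|.$$
By stationarity, we may average over the translates of $Q$ when taking expectations. We use $|Q\triangle(Q+z)|\leq Cr|z|$ and $|\vartheta(Q)-r^2|\leq Cr$. The last term then has mean at most $Cr(1+\E d_{F^{[\eps]}}(0))\leq Cr/\eps$. By the Cauchy--Schwarz inequality and Lemma \ref{walk}, the first sum has mean at most
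$$\frac{Cr}N\,\E\sum_y\E_y|Z_t|\leq\frac{Cr}N\Big(\E\sum_y\frac1{V_{F(0)}(y)}\Big)^{1/2}\Big(3N\,\E d_{F^{[\eps]}}(0)^2\Big)^{1/2}.$$
It remains to check that $\E[1/V_{F(0)}(y)]\leq C$ for each site. In (L) the cells have area one. In (R), let $a$ be the minimum of $n/2$ and the distance from $y$ to its second nearest site. The cell of $y$ contains half of $B(y,a/2)$, and $\P(a<x)\leq Cx^4$ for $x\leq1/2$. This suffices.
\end{proof}

\section{Stability of the erosion}

This section is deterministic. For a finite set $F\subset\T_n$ and $u:F\to\R$, define
$$\En_F(u)=\sum_e\frac{\mathrm{length}(e)}{2|y-z|}\,\big(u(y)-u(z)\big)^2.$$
The sum runs over the edges $e$ of the periodic Voronoi diagram of $F$, modulo periods, and $y,z\in\R^2$ are the two sites that $e$ separates. For a signed measure $\zeta$ on $F$ with total mass zero, let
$$\|\zeta\|_F=\sup\{\zeta(u):\En_F(u)\leq1\}.$$
This is a discrete $H^{-1}$ norm. Let $\tau_\mu(x,r)$ be the first time when $\mu_t$ vanishes on the closed disc of centre $x$ and radius $r$. For two measures of the same mass, put
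$$\Delta(\mu,\mu')^2=\int_{\T_n}\int_0^\infty\big(\tau_\mu(x,r)-\tau_{\mu'}(x,r)\big)^2\,2r\,\d r\,\d x.$$

\begin{Thm}\label{stab}
If $\mu$ and $\mu'$ are positive measures on a finite set $F$, with the same mass, then
$$\Delta(\mu,\mu')\leq\|\mu-\mu'\|_F.$$
\end{Thm}

We shall use the theorem on the unit torus $\T=\T_1$, in a form that does not involve $F$. Let $\D_i$ be the partition of $\T$ into dyadic squares of side $2^{-i}$, and let
$$q_i(\zeta)=\Big(\sum_{Q\in\D_i}\zeta(Q)^2\Big)^{1/2}.$$
Let $\rho(\mu)$ be the minimum of $1$ and the least distance between two atoms of $\mu$. For $j\geq1$, let $J$ be the least integer such that $J\geq j$ and $2^{-J}\leq\rho(\mu)/10$. Put $H_j(\mu)=\sum_{i=j}^Jq_i(\mu)$.

\begin{Cor}\label{dyadic}
If $\mu$ and $\mu'$ are finitely supported positive measures on $\T$ with the same mass, then for every $j\geq1$,
$$\Delta(\mu,\mu')\leq C\Big(\sum_{i=1}^jq_i(\mu-\mu')+H_j(\mu)+H_j(\mu')\Big).$$
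\end{Cor}

The theorem rests on the next lemma, which controls the energy when a site is added. It is reminiscent of Rippa's theorem on Delaunay triangulations \cite{Rip}. The functional $\Phi$ in its proof is the Kantorovich functional of semi-discrete optimal transport. Concavity inequalities were used to study the stability of that problem by Delalande and Mérigot \cite{DM}.

\begin{Lem}\label{brunn}
Let $F'=F\cup\{y\}$, with $F$ nonempty and $y\notin F$. Put $b=V_{F'}-V_F$ and $G=\int_{\T_n}(d_F^2-d_{F'}^2)$. For every $u:F'\to\R$,
$$\En_{F'}(u)-\En_F(u)\leq b(u)^2/G.$$
\end{Lem}
\begin{proof}
For $h\in\R$, let
$$\Phi_F(h)=\int_{\T_n}\max_{z\in F}\big(hu(z)-\dist(x,z)^2\big)\,\d x.$$
Then $\Phi_F'(h)$ is the sum over $z$ of $u(z)$ times the area of the region where $z$ attains the maximum. This region is a polygon. Its side facing a neighbour $z'$ is the Voronoi side, moved outwards by $h(u(z)-u(z'))/(2|z-z'|)$. Constraints that touch the Voronoi cell only at a vertex change the area by $O(h^2)$. Hence $\Phi_F'(0)=V_F(u)$ and $\Phi_F''(0)=\En_F(u)$.

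The function $\Gamma=\Phi_{F'}-\Phi_F$ thus satisfies
$$\Gamma(0)=G>0,\qquad\Gamma'(0)=b(u),\qquad\Gamma''(0)=\En_{F'}(u)-\En_F(u).$$
Let $S$ be the square of side $n$ centred at $y$. Then $\Gamma(h)=\int_Sg(x,h)_+\,\d x$, where
$$g(x,h)=\min_z\big[h(u(y)-u(z))+|x-z|^2-|x-y|^2\big]$$
and $z$ runs over the lifts of the points of $F$. Each bracket is affine in $(x,h)$, so $g$ is concave. Therefore $\Gamma(h)$ is the volume of the section at height $h$ of the convex set
$$\{(x,a,h):x\in S,\ 0\leq a\leq g(x,h)\}.$$
By the Brunn--Minkowski inequality, $\Gamma^{1/3}$ is concave near $0$. In particular $\Gamma(0)\Gamma''(0)\leq\Gamma'(0)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
Let $\mu^\theta=(1-\theta)\mu+\theta\mu'$. We can cut $[0,1]$ into finitely many intervals, on each of which the labelling in (\ref{lin}) is fixed and the $T_k$ are affine in $\theta$. Consider one of these intervals and denote the slopes by $\dot T_k$. Then $\mu'-\mu=\sum_k\dot T_kb_k$, and $\dot T_1=0$ because $T_1=|\mu|/N$.

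For $k\geq2$, we have $\tau_{\mu^\theta}(x,r)=T_k$ on the set $\{d_{F_k}(x)\leq r<d_{F_{k-1}}(x)\}$. The measure of this set under $2r\,\d r\,\d x$ is $G_k=\int(d^2_{F_{k-1}}-d^2_{F_k})$. Outside these sets, $\tau_{\mu^\theta}$ equals $0$ or $T_1$. So the squared norm of $\partial_\theta\tau_{\mu^\theta}$ in $L^2(2r\,\d r\,\d x)$ is
$$A=\sum_{k\geq2}G_k\dot T_k^2.$$
Since $b_k$ is carried by $F_k$ and $b_k(y_k)>0$, we can define $u$ recursively by $u(y_1)=0$ and $b_k(u)=G_k\dot T_k$ for $k\geq2$. Then $(\mu'-\mu)(u)=A$. Summing Lemma \ref{brunn} over $k$ gives $\En_F(u)\leq A$. Hence $A\leq\|\mu'-\mu\|_F\sqrt A$, that is, $\sqrt A\leq\|\mu'-\mu\|_F$. As $\tau_{\mu^\theta}(x,r)$ is continuous in $\theta$, we conclude by integrating over $\theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dyadic}]
Let $\Lambda_i$ be the lattice of the lower left corners of the squares of $\D_i$. Let $\mu^{(i)}$ be obtained from $\mu$ by moving the mass of each square to this corner. On $\Lambda_i$, the energy is half the sum of the squared increments along the lattice edges. We apply the triangle inequality for $\Delta$ to the chain
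$$\mu,\ \mu^{(J)},\ \ldots,\ \mu^{(j)},\ \mu'^{(j)},\ \ldots,\ \mu',$$
and bound each step by Theorem \ref{stab}.

$\bullet$ Write $\rho=\rho(\mu)$. An atom $y$ of $\mu$ is alone in its square of $\D_J$, and is within $\rho/7$ of the corner $y'$. Suppose $y\neq y'$, and let $F$ be the union of the supports of $\mu$ and $\mu^{(J)}$. The points of the bisector of $[y,y']$ within $\rho/10$ of the midpoint are closer to $y$ and $y'$ than to any other point of $F$. So $(u(y)-u(y'))^2$ has weight at least $1/2$ in $\En_F(u)$. By the Cauchy--Schwarz inequality, $\Delta(\mu,\mu^{(J)})\leq\sqrt2\,q_J(\mu)$.

$\bullet$ From $\mu^{(i+1)}$ to $\mu^{(i)}$, the mass of each $Q\in\D_i$ moves among the four points of $\Lambda_{i+1}\cap Q$. These points are joined by four lattice edges, which are distinct for distinct $Q$. Hence $\Delta(\mu^{(i+1)},\mu^{(i)})\leq Cq_i(\mu)$.

$\bullet$ Let $\zeta=\mu-\mu'$ and $u:\Lambda_j\to\R$. Let $u_Q$ be the average of $u$ over $\Lambda_j\cap Q$, and let $\hat Q$ be the dyadic parent of $Q$. As $\zeta(\T)=0$,
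$$(\mu^{(j)}-\mu'^{(j)})(u)=\sum_{i=1}^j\sum_{Q\in\D_i}\zeta(Q)\,(u_Q-u_{\hat Q}).$$
By the Poincaré inequality on a square grid, $(u_Q-u_{\hat Q})^2$ is at most $C$ times the energy of the edges inside $\hat Q$. In dimension two this constant does not depend on the size of the grid. Hence $\Delta(\mu^{(j)},\mu'^{(j)})\leq C\sum_{i\leq j}q_i(\zeta)$.
\end{proof}

\section{The limit on the torus}

We now rescale the hardware to the unit torus $\T$. For $s\geq0$ and for a dyadic square $Q\subset\T$, let
$$\eta^n_s=\frac1{\sigma n}\sum_{y\in F_{\lceil\sigma ns\rceil}}\delta_{y/n},\qquad\beta^n(Q)=\frac{W(nQ)}{\sigma n},$$
with $F_0=\varnothing$ and $F_k=F_N$ for $k>N$. By the central limit theorem, $\beta^n$ converges in law to the centred Gaussian family $\beta$ with covariance $|Q\cap Q'|-|Q||Q'|$. This is white noise on $\T$ with its mean removed. The constant $\sigma^2$ is $\mathrm{Var}(m_y)$ in (L) and $\E m_y^2$ in (R).

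\begin{Thm}\label{torus}
There is a continuous increasing process $(\nu_s)_{s\geq0}$ of measures on $\T$, which is a measurable function of $\beta$, such that for both (L) and (R),
$$(\beta^n,\eta^n)\Longrightarrow(\beta,\nu)\qquad(n\to\infty).$$
The measures converge weakly, locally uniformly in $s$. For every $s>0$ outside a countable set, $n^{-1}F_{\lceil\sigma ns\rceil}$ converges jointly to $\supp\nu_s$ in the Hausdorff metric. Finally, for every $s>0$ and every dyadic square $Q$ of side $r$,
\begin{equation}\label{eq}
\nu_s=\int_0^sV_{\supp\nu_u}\,\d u,\qquad\E\big(\nu_s(Q)-s|Q|-\beta(Q)\big)^2\leq Cr/s.
\end{equation}
\end{Thm}

\begin{Rque}
By (\ref{eq}), $\nu$ is an erosion with time $-s$, started at time $-\infty$ from white noise plus an infinite uniform density. It also shows that $\beta$ can be recovered from $\nu$.
\end{Rque}

The proof is a Cauchy argument. We first set up a coupling. Lemma \ref{outer} then reduces the comparison of two hardwares to a bounded range of scales, and Lemma \ref{inner} deals with that range. The two are combined in Proposition \ref{cauchy}. \\

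By Skorokhod's representation theorem, we can construct $\beta$ and all the hardwares, of both types, on one space, so that $\beta^n(Q)\to\beta(Q)$ in probability for every dyadic $Q$. We take the hardwares conditionally independent given $\beta$. The fourth moments of $\beta^n(Q)$ are bounded, so the convergence holds in $L^2$.

Let $\nu^n_s$ be the image of $\mu^{[\sigma s/n]}/(\sigma n)$ under $x\mapsto x/n$. Erosion commutes with this scaling, so $\nu^n_s$ is the state at lead $s$ of an erosion on $\T$. Its initial mass $M/(\sigma n)$ tends to infinity. On the event that this mass exceeds $s$,
\begin{equation}\label{push}
|\nu^n_s|=s,\qquad\nu^n_s=\int_0^sV_{\supp\nu^n_u}\,\d u.
\end{equation}
Below, $s$ stays in a bounded range as $n\to\infty$. The complementary event has vanishing probability, and it is discarded only from bounded quantities, so we do not mention it again.

The intensity of $\nu^n_s$ is at most $s$ times Lebesgue measure. For $Q$ of side $r\geq1/n$ and $n$ large, Propositions \ref{apriori} and \ref{fluct} give
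\begin{equation}\label{resc}
\E\int_\T d^2_{\supp\nu^n_s}\leq\frac C{s^2},\qquad\E\,\nu^n_s(Q)^3\leq C(r+sr^2)^3,
\end{equation}
\begin{equation}\label{low}
\limsup_{n\to\infty}\E\big(\nu^n_s(Q)-s|Q|-\beta(Q)\big)^2\leq Cr/s.
\end{equation}

Consider two hardwares of sizes $n$ and $n'$, each of either type. Write $d_u,p_u$ and $d'_u,p'_u$ for the distance and nearest point maps of $\supp\nu^n_u$ and $\supp\nu^{n'}_u$, and put $\zeta_s=\nu^n_s-\nu^{n'}_s$. For an interval $I$, let $w_I(x,r)$ be the length of the set of $u\in I$ such that exactly one of $d_u(x)$, $d'_u(x)$ exceeds $r$. Define
$$A(I)=\E\int_\T\int_0^\infty w_I(x,r)^2\,2r\,\d r\,\d x.$$
As $w_I$ is nonnegative and additive in $I$, the function $A$ is increasing and superadditive. As $d_u$ and $d'_u$ are monotone in $u$, we have $w_{]0,s]}=|\tau_{\nu^n_s}-\tau_{\nu^{n'}_s}|$. Thus $A(]0,s])$ is the mean of $\Delta(\nu^n_s,\nu^{n'}_s)^2$.

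In what follows, $s\geq2$ and $K\geq1$ are powers of two, and $\|\cdot\|_2$ is the norm of $L^2(\P)$. Upper limits are taken along any sequence of pairs with $n,n'\to\infty$.

\begin{Lem}\label{outer}
We have
$$\limsup A(]0,s])^{1/2}\leq CK^{-1/4}+C\limsup\sum_{s/K\leq2^i\leq Ks}\|q_i(\zeta_s)\|_2.$$
Moreover $\limsup A(]0,s])\leq C_0$ for an absolute constant $C_0$.
\end{Lem}
\begin{proof}
Apply Corollary \ref{dyadic} with $2^j=Ks$. Summing (\ref{low}) over the $4^i$ squares of $\D_i$ gives
\begin{equation}\label{lowq}
\limsup\|q_i(\zeta_s)\|_2\leq C(2^i/s)^{1/2}.
\end{equation}
So the indices with $2^i<s/K$ contribute at most $CK^{-1/2}$.

For $s\leq2^i\leq n$, the Cauchy--Schwarz inequality and (\ref{resc}) give
$$\E q_i(\nu^n_s)^2\leq\Big(\E\sum_{Q\in\D_i}\nu^n_s(Q)\Big)^{1/2}\Big(\E\sum_{Q\in\D_i}\nu^n_s(Q)^3\Big)^{1/2}\leq C(s2^{-i})^{1/2}.$$
So the indices with $Ks\leq2^i\leq n$ contribute at most $CK^{-1/4}$ to $\|H_j(\nu^n_s)\|_2$.

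The remaining terms of $H_j(\nu^n_s)$ add up to at most $Jq$, where $q=q_{\lfloor\log_2n\rfloor}(\nu^n_s)$, because $q_i$ is nonincreasing in $i$ for a positive measure. The least distance between the rescaled sites is $1/n$ in (L). In (R), it is less than $a$ with probability at most $CN^2a^2$. Hence $\E J^4\leq C(\log n)^4$ for $n$ large. Since $q\leq s$,
$$\|Jq\|_2\leq C\log n\,\big(s^2\,\E q^2\big)^{1/4}\longrightarrow0.$$
This proves the first claim. For the second, take $K=1$ and use (\ref{lowq}) for the only remaining term.
\end{proof}

\begin{Lem}\label{inner}
For every bounded interval $I$,
\begin{equation}\label{transp}
\int_I\int_\T\dist(p_u(x),p'_u(x))\,\d x\,\d u\leq C\Big(\mathrm{length}(I)\int_\T\int_0^\infty w_I\,2r\,\d r\,\d x\Big)^{1/2}.
\end{equation}
If $0<\delta<1$ and $s/K\leq2^i\leq Ks$, then for $n,n'$ large,
$$\E q_i(\zeta_s)^2\leq CK^3\Big(\delta+\delta^{-3/2}A(]\delta s,s])^{1/4}\Big)^{1/2}+o(1).$$
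\end{Lem}
\begin{proof}
Along a line parallel to an axis, $d_u^2$ is $1$-periodic and its second derivative is at most $2$ in the sense of distributions. So its derivative has total variation at most $4$ over a period. Let $f=d_u^2-d_u'^2$. Comparing the partial derivatives of $f$ with its difference quotients of step $h$, we get
$$\int_\T|\nabla f|\leq\frac Ch\int_\T|f|+Ch\qquad\text{for all }h>0.$$
Hence $\int|\nabla f|\leq C(\int|f|)^{1/2}$. Now $\dist(p_u,p'_u)\leq|\nabla f|/2$, and
$$\int_I|d_u^2(x)-d_u'^2(x)|\,\d u=\int_0^\infty w_I(x,r)\,2r\,\d r.$$
Then (\ref{transp}) follows from the Cauchy--Schwarz inequality in $u$.

Take $I=]\delta s,s]$. Then $w_I(x,r)=0$ unless $r<\max(d_{\delta s}(x),d'_{\delta s}(x))$. By (\ref{resc}),
$$\E\int\!\!\int w_I\,2r\,\d r\,\d x\leq\frac{CA(I)^{1/2}}{\delta s}.$$
So the left side of (\ref{transp}) has mean at most $C\delta^{-1/2}A(I)^{1/4}$.

By (\ref{push}), $\sum_{Q\in\D_i}|\zeta_s(Q)|$ is at most twice the measure of the set of $(u,x)\in]0,s]\times\T$ for which $p_u(x)$ and $p'_u(x)$ lie in different squares of $\D_i$. For such a pair, one of the following holds:
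\begin{itemize}
\item[-] $u\leq\delta s$;
\item[-] $u\in I$ and $\dist(p_u(x),p'_u(x))>\delta/s$;
\item[-] $p_u(x)$ is within $\delta/s$ of the boundary of a square of $\D_i$.
\end{itemize}
The first case has measure $\delta s$. By Markov's inequality, the second has mean measure at most $Cs\delta^{-3/2}A(I)^{1/4}$. By the bound on the intensity of $\nu^n_s$, the third has mean measure at most $4\delta2^i\leq4K\delta s$. Thus
$$\E\sum_{Q\in\D_i}|\zeta_s(Q)|\leq CKs\big(\delta+\delta^{-3/2}A(I)^{1/4}\big)+o(1).$$
On the other hand, (\ref{resc}) gives $\E\sum_Q|\zeta_s(Q)|^3\leq CK^4/s$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

\begin{Pte}\label{cauchy}
For every $s_0>0$, we have $A(]0,s_0])\to0$ as $n,n'\to\infty$.
\end{Pte}
\begin{proof}
We may assume that $s_0\geq2$ is a power of two. Take a sequence of pairs along which $A(]0,s_0])$ has a limit $a$. Fix $K$, a negative power of two $\delta$, and an integer $L$. Let $s_l=\delta^{-l}s_0$. By superadditivity and Lemma \ref{outer},
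$$\limsup\sum_{l=1}^LA(]\delta s_l,s_l])\leq\limsup A(]0,s_L])\leq C_0.$$
So along a subsequence, there is a fixed $l$ such that $\limsup A(]\delta s_l,s_l])\leq C_0/L$. We apply Lemmas \ref{outer} and \ref{inner} with $s=s_l$. Since $A(]0,s_0])\leq A(]0,s_l])$, we get
$$a^{1/2}\leq CK^{-1/4}+C_K\big(\delta+\delta^{-3/2}L^{-1/4}\big)^{1/4},$$
where $C_K$ depends only on $K$. Let $L\to\infty$, then $\delta\to0$, then $K\to\infty$. This gives $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torus}]
By (\ref{push}), the Wasserstein distance between $\nu^n_s$ and $\nu^{n'}_s$ is bounded, for all $s\leq s_0$, by the left side of (\ref{transp}) with $I=]0,s_0]$. As $w_I$ vanishes for $r\geq1$, Proposition \ref{cauchy} shows that this bound tends to $0$ in probability. So $\nu^n$ converges in probability, locally uniformly in $s$, to a continuous increasing process $\nu$, which is the same for both types. Given $\beta$, the limit is a tail variable of an independent sequence. It is therefore a function of $\beta$. It has intensity $s\,\d x$, so it does not charge the boundary of a given square, and the inequality in (\ref{eq}) follows from (\ref{low}).

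By Lemma \ref{rep}, when $\lceil\sigma ns\rceil$ atoms first remain, their masses are independent standard exponentials. So the rescaled measure at that time differs from $\eta^n_s$, on a given continuous function, by a centred variable of variance $O(1/n)$. In particular its mass, which is its lead, tends to $s$. Since $s\mapsto\nu^n_s$ is $1$-Lipschitz in total variation, $\eta^n_s\to\nu_s$ in probability. Monotonicity in $s$ makes the convergence locally uniform.

Finally, consider a subsequence along which $\nu^n\to\nu$ almost surely. For $0<s<s'$,
\begin{equation}\label{sand}
\supp\nu_s\subset\liminf\,\supp\nu^n_s\subset\limsup\,\supp\nu^n_s\subset\supp\nu_{s'}.
\end{equation}
The first inclusion follows from weak convergence. For the last one, if $x\notin\supp\nu_{s'}$ then $\nu^n_{s'}(B(x,3\delta))\to0$ for some $\delta>0$, and Lemma \ref{clear} applies. So the supports converge at every continuity point of the increasing family $(\supp\nu_s)$. There are countably many discontinuities, and only countably many $s$ are discontinuities with positive probability. At a continuity point the nearest point maps converge almost everywhere, so (\ref{push}) passes to the limit. For every $\delta>0$, with probability tending to one, $n^{-1}F_{\lceil\sigma ns\rceil}$ lies between $\supp\nu^n_{s-\delta}$ and $\supp\nu^n_{s+\delta}$. This completes the proof.
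\end{proof}

\section{The limit in the plane and the cost of the storage}

We now look at the hardware at a time close to $1$, on a scale much smaller than $n$. For $0<s\leq1/\eps$, let $\xi^{\eps,n}_s$ be the image of the periodic measure $\sigma^{-2}\eps\,\mu_{1-s\eps}$ under $x\mapsto\eps x/\sigma$. In these units the torus has side $\ell=\eps n/\sigma$. The process is an erosion with time $-s$, and $\xi^{\eps,n}_s$ has intensity $(s+O(1/\ell))\,\d x$.

\begin{Thm}\label{plane}
As $\eps\to0$ and $\eps n\to\infty$, the process $\xi^{\eps,n}$ converges, in the sense of finite-dimensional distributions for the vague topology, to an increasing process $(\xi_s)_{s>0}$ of measures on $\R^2$. The limit is the same for (L) and (R). Let $\F_s=\supp\xi_s$.

(i) The law of $\xi$ is invariant under the isometries of the plane. For every $a>0$, $(a\F_{as})_{s>0}$ has the law of $(\F_s)_{s>0}$.

(ii) If $k/N\to0$ and $k/\sqrt N\to\infty$, then $\frac k{\sigma N}F_k$ converges in law to $\F_1$, in the sense of locally uniform convergence of the distance functions.

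(iii) Almost surely, $\F_1$ has zero area and Hausdorff dimension at least one. The constant $\gamma=\E\,\dist(0,\F_1)$ belongs to $]0,\infty[$.
\end{Thm}

\begin{Cor}\label{cost}
If $k/N\to0$ and $k/\sqrt N\to\infty$, then $\E D_k\sim\gamma\sigma N/k$. Moreover, as $N\to\infty$,
$$\E\,\mathcal C_N\sim\frac{\gamma\sigma}2\,N\log N.$$
\end{Cor}

In the usual normalization of online matching, with $N$ uniform servers and $N$ uniform requests on the unit torus, the mean cost of the greedy algorithm is thus asymptotic to $\gamma\sqrt{N/2}\,\log N$. \\

To deduce Theorem \ref{plane} from Theorem \ref{torus}, we need to know that the size of the torus is hardly felt locally. Let $U$ be an open disc of radius $\varrho<n/4$, and let $U'$ be the concentric disc of radius $\varrho/2$. Let $\mu^U_t$ be the erosion of the restriction of $\mu$ to $U$, when every point outside $U$ is treated as a site that is never exhausted. It depends only on the sites and masses in $U$.

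\begin{Lem}\label{local}
For $0\leq t<1$, we have $\mu^U_t\geq\mu_t$ on $U$, and $\E(\mu^U_t-\mu_t)(U')\leq C/(1-t)$.
\end{Lem}
\begin{proof}
Suppose that some sites of $U$ are exhausted strictly earlier in $\mu^U$ than in $\mu$, and let $y$ be the first of them to be exhausted in $\mu^U$. Until then, the free set of $\mu^U$ contains that of $\mu$. So $y$ has a smaller cell in $\mu^U$ and has lost no more mass than in $\mu$, which is a contradiction. The free sets are therefore always nested, and comparing the cells gives $\mu^U_t\geq\mu_t$ on $U$.

Take a smooth function $\psi$ with compact support in $U$, such that $0\leq\psi\leq1$, $\psi=1$ on $U'$, and the second derivatives of $\psi$ are bounded by $C\varrho^{-2}$. Let $d$ and $p$ be the distance and nearest point maps of the free set of $\mu^U_t$, which includes the complement of $U$. Since $p(x)-x=-\nabla d^2(x)/2$, Taylor's formula and an integration by parts give
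$$-\partial_t\,\mu^U_t(\psi)=\int_U\psi(p(x))\,\d x\geq\int\psi+\frac12\int d^2\,\mathrm{div}\nabla\psi-\frac C{\varrho^2}\int_Ud^2\geq\int\psi-\frac C{\varrho^2}\int_Ud^2.$$
As $d\leq\min(n,d_{F(t)})$, Proposition \ref{apriori}(i) bounds the mean of the last term by $C(1-t)^{-2}$. Hence
$$\E\mu^U_t(\psi)\leq(1-t)\int\psi+\frac C{1-t}.$$
By stationarity, $\E\mu_t(\psi)=\E(M/N-t)_+\int\psi\geq(1-t)\int\psi$. The result follows by subtraction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
We work in the rescaled units. Fix finitely many values $s_i$ and continuous compactly supported functions $\varphi_i$. Let $\mathcal L(\eps,n)$ be the law of the vector $(\xi^{\eps,n}_{s_i}(\varphi_i))_i$. We measure distances between laws in the bounded Lipschitz metric. \\

STEP 1: the size of the torus does not matter. Let $K$ be large and suppose $\ell\geq K^2$. Take for $U$ the centred disc of radius $K$. By Lemma \ref{local}, the rescaled mean discrepancy on $U'$ at parameter $s$ is at most $C/s$. Let $v$ be independent and uniform on the centred disc of radius $K/4$, and replace each $\varphi_i$ by $\varphi_i(\cdot-v)$. By stationarity this does not change $\mathcal L(\eps,n)$. If we now replace $\mu$ by $\mu^U$, the $i$-th coordinate changes in mean by at most $C\|\varphi_i\|_{L^1}/(s_iK^2)$.

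In (L), the law of $\mu^U$ does not depend on $n$. In (R), the number of sites in $U$ is binomial, with success probability at most $C/K^2$. So the sites in $U$ are within $C/K^2$, in total variation, of a Poisson process. In both cases, $\mathcal L(\eps,n)$ is within $O(K^{-2})$ of a law that does not depend on $n$, uniformly in $\eps$. \\

STEP 2: convergence. Choose $n'=\lceil\sigma K^2/\eps\rceil$, so that the side $\ell'$ tends to $K^2$ as $\eps\to0$. On this torus, replace the time $1-s\eps$ by the lead $s\eps$. The difference is a stationary measure of constant sign, with total mass at most $|M-N|$ before rescaling. Its rescaled intensity is therefore $O(K^{-2})$. After this replacement, the measure is the dilation by $\ell'$ of $\ell'\nu^{n'}_{s\ell'}$. We showed in the proof of Theorem \ref{torus} that it converges in law as $\eps\to0$, to a limit that is the same for both types.

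Since $K$ is arbitrary, the laws $\mathcal L(\eps,n)$ form a Cauchy family, with the same limit for both types. The intensities are bounded, so this defines random measures $\xi_s$. They increase with $s$ and have intensity at most $s\,\d x$. \\

STEP 3: proof of (i) and (ii). Translation invariance is inherited from $\mu$. The Poisson approximation of Step 1 is invariant under rotations and reflections, hence so is $\xi$. The identity $\xi^{a\eps,n}_s(A)=a\,\xi^{\eps,n}_{as}(A/a)$ gives the scaling property.

Realize the convergence almost surely for all rational $s$. The inclusions (\ref{sand}) hold for $\xi$, with the same proof. Together with Proposition \ref{apriori}(i), they show that $\F_s$ is nonempty. For each $x$, the process $\dist(x,\F_s)$ is monotone in $s$, and its value at $s$ has the law of $\dist(0,\F_1)/s$. It is therefore almost surely continuous at each given $s$. So the distance functions of $\supp\xi^{\eps,n}_s$ converge to that of $\F_s$. The convergence is locally uniform because they are $1$-Lipschitz.

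Take $\eps=k/N$. As $k/\sqrt N\to\infty$, for every $\delta>0$ the set $F_k$ lies between $F(1-(1-\delta)\eps)$ and $F(1-(1+\delta)\eps)$ with probability tending to one. This proves (ii). By Proposition \ref{apriori}(i), the variables $kD_k/N$ are uniformly integrable, and $\gamma<\infty$. \\

STEP 4: proof of (iii). By Proposition \ref{apriori}(ii) and Fatou's lemma, $\E\exp(\xi_1(Q)/2r)\leq C$ for every square $Q$ of side $r\leq1$. By the Borel--Cantelli lemma, $\xi_1(Q)\leq6r\log(1/r)$ for all small enough dyadic squares in a bounded region. As $\xi_1\neq0$, the mass distribution principle shows that $\F_1$ has dimension at least one.

It remains to prove that $\P(0\in\F_1)=0$, which implies both that $\F_1$ has zero area and that $\gamma>0$. Let $\F_0=\bigcap_{s>0}\F_s$. By scaling, $\P(0\in\F_s)$ does not depend on $s$, so it equals $\P(0\in\F_0)$. The law of $\dist(x,\F_0)$ is invariant under dilations, so this distance is $0$ or $\infty$. Applying this to all rational $x$, we see that $\F_0$ is either empty or the whole plane. Thus $\P(0\in\F_1)=\P(\F_0=\R^2)$.

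As in Theorem \ref{torus}, the erosion equation passes to the limit:
$$\xi_s-\xi_{s'}=\int_{s'}^sV_{\F_u}\,\d u\qquad(0<s'<s).$$
Indeed, by Proposition \ref{apriori}(i), distant points $x$ contribute uniformly little to $\int\varphi(p(x))\,\d x$ when $\varphi$ has compact support. Since $\xi_{s'}\to0$ as $s'\to0$, on the event $\{\F_0=\R^2\}$ the measure $\xi_1$ is Lebesgue measure.

Now let $Q$ be a square of side $r$. As in Step 2, replacing the time $1-\eps$ by the lead $\eps$ has no effect on the limit. Proposition \ref{fluct} and the central limit theorem for $W$ then show that $\xi_1(Q)-r^2$ is distributed as the sum of a centred Gaussian variable of variance $r^2$ and an error with second moment at most $Cr$. Hence $\P(\xi_1(Q)=r^2)\to0$ as $r\to\infty$, and $\P(\F_0=\R^2)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cost}]
The first claim follows from Theorem \ref{plane}(ii) and the uniform integrability noted in Step 3. For the second, write $\E\,\mathcal C_N=\sum_{k=1}^N\E D_k$ and fix a large $a$. Since $\E D_k\leq\min(n,CN/k)$, the indices $k\leq a\sqrt N$ and $k\geq N/a$ contribute $O(aN)$. For the other indices, $k\,\E D_k/N$ is uniformly as close to $\gamma\sigma$ as we wish, provided $a$ is large. The sum of $1/k$ over them is asymptotic to $\frac12\log N$.
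\end{proof}

\section{Complements}

\subsection{Other dimensions}
Theorem \ref{stab} holds in every dimension, with the same proof, once the length of an edge is replaced by the area of a facet. The plane enters through Lemma \ref{outer}. In dimension $d$, the fluctuations of white noise at scale $r$ carry an $H^{-1}$ energy of order $r^{2-d}$ per unit volume. For $d=2$ all dyadic scales have the same weight, and this is why a bounded total discrepancy forces agreement at some scale. For $d\geq3$ the small scales dominate. Our argument then gives no convergence, and we leave this case open.

\subsection{Questions on the planar limit}
We have no closed form for $\gamma$. We expect $\F_1$ to have dimension exactly one, just as the limiting free space on the line has dimension $1/2$, but only the lower bound is proved here. Finally, Lemma \ref{rep} is specific to files of unit size. We expect files of random size with finite variance, split among the nearest free sites in the spirit of \cite{B1,B2}, to give the same limit with another value of $\sigma$.

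\end{document}
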